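\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vx}{{\mathbf x}}
\newcommand{\vw}{{\mathbf w}}
\newcommand{\va}{{\mathbf a}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Err}{{\mathcal E}}
\newcommand{\lap}{\lessapprox}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}


\begin{document}
\title{The efficient recovery of sparse signals from few Fourier magnitudes}
\author{Claude}
\date{Autonomous unpublished manuscript}

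\begin{abstract}
We consider the recovery of a $k$-sparse signal in $\C^n$ from magnitudes of its Fourier transform, without masks or a reference signal. Known guarantees for efficient and stable algorithms need about $k^2$ magnitudes and do not go beyond sparsity $\sqrt n$. We show that $k\,\mathrm{polylog}(n)$ nonadaptive magnitudes suffice, for sparsity up to $n/\mathrm{polylog}(n)$, when the signal has a random support and independent amplitudes of bounded dynamic range. The algorithm runs in nearly linear time. Below a noise threshold it finds the support exactly, and its error is proportional to the noise. The method is to continue the measured intensity into the unit disc and to factor it on circles of increasing radius.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Compressive phase retrieval}
Let $\vx\in\C^n$ have $k$ nonzero entries. Compressive phase retrieval asks for $\vx$, given
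\[
y_j=\abs{\ip{\va_j,\vx}}^2+w_j,\qquad j=1,\ldots,m,
\]
where the vectors $\va_j$ are known and $\vw=(w_1,\ldots,w_m)$ is noise. For Gaussian vectors, $m=O(k\log(n/k))$ measurements determine $\vx$ stably. Eldar and Mendelson \cite{EM} proved this over $\R$. Xia and Xu \cite{XX} proved it over $\C$ by showing that $\ell_1$ minimization has error
\begin{equation}\label{eq:XX}
O\bigl(\|\vw\|_2/(\sqrt m\,\|\vx\|_2)\bigr).
\end{equation}
Their program is nonconvex. For signals with entries of comparable size, the known polynomial-time algorithms need about $k^2$ Gaussian measurements \cite{LV,CLM}, and there is evidence that this is unavoidable \cite{AV,LBP}. Efficient recovery from a nearly linear number of measurements is possible if one may design the vectors $\va_j$ or place masks in front of the signal \cite{IVW,PYLR,YPB}.

\subsection{Fourier measurements}
The problem was first posed, by Moravec, Romberg and Baraniuk \cite{MRB}, for the data of a diffraction experiment:
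\begin{equation}\label{eq:model}
y_j=\abs{\hat\vx(\omega_j)}^2+w_j,\qquad
\hat\vx(\omega):=\sum_{l=0}^{n-1}x_l\,\chi(l\omega),\qquad
\chi(\omega):=e^{2\pi\mathrm{i}\omega}.
\end{equation}
Regard $\vx$ as a finitely supported sequence on $\Z$. The data do not change under a global phase, a translation, or the conjugate reflection $x_l\mapsto\bar x_{-l}$. We write $\dist(\vx',\vx)$ for the $\ell_2$ distance modulo these operations.

The function $\abs{\hat\vx}^2$ is the Fourier transform of the autocorrelation of $\vx$, which has up to $k^2$ nonzero entries. Existing guarantees first recover the autocorrelation and then sort its entries into pairs of support points. Each stage imposes a quadratic restriction.

The first restriction is on $m$. The sufficient condition in \cite{MRB} and the algorithm in \cite{JOH13} use about $k^2\log n$ magnitudes, and Prony's method uses order $k^2$ \cite{BP}. The second restriction is on $k$, and it remains when all of $\abs{\hat\vx}$ is known. Once $k\gg\sqrt n$, a typical entry of the autocorrelation is a sum over many pairs. Jaganathan, Oymak and Hassibi \cite{JOH17} recover most signals with $k=O(n^{1/2-c})$ from exact data, and most signals with $k=O(n^{1/4-c})$ from noisy data. Integer signals of any sparsity can be treated by factoring polynomials \cite{RS,SSL}, but this requires the complete and exact autocorrelation.

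The following question therefore remains. {\em Can a sparse signal be recovered stably, in polynomial time, from a number of Fourier magnitudes that is nearly linear in $k$?}

\subsection{Our contribution}
We answer this question affirmatively for random signals.

\begin{definition}
Let $\kappa\geq1$. A random vector $\vx\in\C^n$ is a $(k,\kappa)$-random signal if its entries are independent and have a common mean, each entry is nonzero with probability $k/n$, and every nonzero entry has modulus in $[1,\kappa]$.
\end{definition}

The amplitudes may be real or complex, discrete or continuous, and their law need not be known. Random $0/1$ signals are included.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\geq3$, put $\Gamma:=(\kappa\log n)^C$, and assume that $\Gamma\leq k\leq n/\Gamma$. Section \ref{sec:alg} describes a random list of
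\[
m\leq k\,\Gamma^2
\]
frequencies in $\frac1{4n}\Z$ and an algorithm, both depending only on $(n,k,\kappa)$. Let $\vx$ be a $(k,\kappa)$-random signal, and let the noise in \eqref{eq:model} be $\vw=\vw'+\vw''$, where
\[
\vw'\sim\mathcal N(0,\sigma^2\mathbf I_m),\qquad \sigma\leq\sqrt k/\Gamma,\qquad \|\vw''\|_2\leq\sqrt m/\Gamma .
\]
Here $\vx$, $\vw'$ and the frequencies are independent, while $\vw''$ may depend on all of them. Then, with probability at least $1-2\sqrt{k/n}$, for every $\epsilon\in(0,1)$ the algorithm uses at most $n\Gamma\log(2/\epsilon)$ arithmetic operations and returns $\vx^\#$ with
\begin{equation}\label{eq:error}
\dist(\vx^\#,\vx)\leq\frac{12\,\|\vw\|_2}{\sqrt m\,\|\vx\|_2}+\epsilon .
\end{equation}
The support of $\vx^\#$ equals that of $\vx$, up to translation and reflection.
\end{theorem}

The bound \eqref{eq:error} has the same form as the Gaussian bound \eqref{eq:XX}. For fixed $\kappa$ the number of measurements is optimal up to logarithmic factors, since continuous amplitudes have order $k$ degrees of freedom. All the measurements can be computed from the autocorrelation by one FFT, so we also obtain the following corollary.

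\begin{corollary}
Let $\Gamma\leq k\leq n/\Gamma$. With probability at least $1-2\sqrt{k/n}$, a $(k,\kappa)$-random signal can be recovered to accuracy $\epsilon$ from its autocorrelation, or equivalently from the magnitudes of its $2n$-point DFT, in $O(n\Gamma\log(2/\epsilon))$ operations.
\end{corollary}

To our knowledge, no efficient and stable algorithm was previously known to work with $k^{2-c}$ unmasked Fourier magnitudes, or at sparsity $n^{1/2+c}$, for any fixed $c>0$.

The theorem has three limitations. It concerns random signals whose amplitudes are bounded below, and we have not optimized the exponent $C$. A typical intensity has size $k$, so the admissible relative noise is about $k^{-1/2}$ if it is random and about $k^{-1}$ if it is arbitrary. Finally, the frequencies come from an oversampled grid. The result does not apply to the periodic problem of crystallography, for which we refer to \cite{BE,ZZ}.

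The proof starts from a factorization. Let $L$ be the polynomial whose coefficients are the entries of $\vx$ read from the left, and let $R$ have the conjugate entries read from the right. On the unit circle, $P=LR$ equals $\abs{\hat\vx}^2$ times a power of $z$. On the circle of radius $e^{-1/t}$, only about $K=kt/n$ nonzero entries at each end of $\vx$ contribute appreciably. One value of $P$ on this circle can be computed from about $n/t$ neighbouring intensities. We show that about $K$ values suffice to pass from one circle to a slightly larger one. Each circle therefore costs about $k$ measurements, and the full autocorrelation is never formed.

Several ingredients have precedents. Working inward from the ends of an autocorrelation goes back to Fienup \cite{Fienup} and to Skiena, Smith and Lemke \cite{SSL}. Our first step is a version of the intersection step of \cite{JOH17}. Short windows of neighbouring samples are standard in sparse Fourier transforms \cite{HIKP}. Estimates of random submatrices by decoupling follow Bourgain and Tzafriri \cite{BT}.

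\section{The measurements and the algorithm}\label{sec:alg}

\subsection{Notation}
Set
\[
N:=4n,\quad p:=k/n,\quad \Lambda:=\kappa\log n,\quad D:=20\log n,\quad \eta:=\Gamma^{-1/20}.
\]
Thus $p\leq\eta^{20}$, $k\geq\eta^{-20}$ and $n\geq\eta^{-40}$. We write $a\lap b$ if $a\leq\Lambda^{C_0}b$ for an absolute constant $C_0$ that does not depend on $C$. The constant $C$ is chosen last, so that each of the finitely many factors $\Lambda^{C_0}$ below is at most $10^{-3}\eta^{-1/2}$. For large $C$, the hypothesis $\Gamma^2\leq n$ also forces $n$ to be large.

Let $j_-$ and $j_+$ be the first and last points of $\supp\vx$, and let $d:=j_+-j_-$. Define
\[
L(z):=\sum_{j=0}^dx_{j_-+j}z^j,\qquad R(z):=\sum_{j=0}^d\bar x_{j_+-j}z^j,\qquad P:=LR,\qquad Q:=z^{n-d}P.
\]
We identify a polynomial $F$ with its coefficient sequence $(F_j)$. Then $\supp R=d-\supp L$, and
\begin{equation}\label{eq:circle}
P(\chi(\omega))=\chi(d\omega)\abs{\hat\vx(\omega)}^2,\qquad Q(\chi(\omega))=\chi(n\omega)\abs{\hat\vx(\omega)}^2 .
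\end{equation}
Exchanging $L$ and $R$ amounts to a conjugate reflection of $\vx$.

Let $t_0:=\eta^{-2}/p$ and $t_i:=\min\{(1+1/D)^it_0,n\}$ for $1\leq i\leq I$, where $I\lap1$ is the first index with $t_I=n$. Put $s_0:=3Dt_0$, which is at most $n/4$, and $s_i:=\min\{Dt_i,n\}$ for $1\leq i\leq I$. The numbers $t_i$, $s_i$ and $\infty$ are called \emph{scales}. For a scale $t$, define
\[
K_t:=p\min\{t,n\}\geq\eta^{-2},\qquad
\ip{F,G}_t:=\sum_jF_j\bar G_je^{-2j/t},\qquad \|F\|_t:=\ip{F,F}_t^{1/2},
\]
\[
T_t:=\supp L\cap[0,Dt],\qquad T_t':=\supp R\cap[0,Dt].
\]
At the scale $t=\infty$ this is the ordinary $\ell_2$ norm.

\subsection{The measurements}
The next lemma lets us evaluate $P$ and $Q$ inside the disc.

\begin{lemma}\label{lem:window}
For $0<t\leq n$ there are explicit numbers $\gamma_q$, $\abs q\leq DN/t$, such that $\abs{\gamma_q}\leq3t/N$ and
\[
\Bigl|\sum_q\gamma_q\chi(qj/N)-e^{-j/t}\Bigr|\leq n^{-19}\qquad\text{for }0\leq j\leq2n.
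\]
\end{lemma}

\begin{proof}
Let $\Psi$ be the $N$-periodic function equal to $e^{-u/t}$ on $[-t,N-t)$. Put $\tau:=1/(2\sqrt D)$ and $W(u):=e^{-\tau^2/2}\,\E\Psi(u+t\tau Z)$, where $Z\sim\mathcal N(0,1)$. If $0\leq u\leq2n$, then $\Psi(u+t\tau Z)=e^{-u/t-\tau Z}$ unless $\abs{\tau Z}\geq1$. This event has probability at most $2e^{-2D}$, so Cauchy--Schwarz gives $W(u)=e^{-u/t}+O(e^{-D})$.

Let $\gamma_q$ be the Fourier coefficients of $W$. They are those of $\Psi$, which have modulus at most $3t/N$, multiplied by $e^{-\tau^2/2}\exp(-\frac{\pi^2}{2D}(qt/N)^2)$. For $\abs q>DN/t$ this factor is at most $e^{-4\abs qt/N}$, so these terms contribute $O(e^{-4D})$ in total. Since $e^{-D}=n^{-20}$, the lemma follows.
\end{proof}

Let $\Omega:=\frac1N\Z/\Z$, and let $\abs\theta$ denote the distance from $\theta\in\Omega$ to $0$. For each finite scale $t$, draw $M_t:=\lceil\Gamma K_t\rceil$ independent uniform points $\theta_l\in\Omega$, and measure at all the frequencies
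\[
\theta_l+q/N,\qquad \abs q\leq DN/t .
\]
Repeated frequencies count as separate measurements. Each finite scale uses between $\Gamma k$ and $24D\Gamma k$ measurements. For $t=\infty$, measure at $M_\infty$ independent uniform points $\theta_l$, where $M_\infty$ is the total number of measurements at the finite scales. Thus
\[
m=2M_\infty\lap\Gamma k,\qquad M_t\geq\Gamma K_t\quad\text{for every scale }t.
\]

The \emph{nodes} of scale $t$ are $\zeta_l:=e^{-1/t}\chi(\theta_l)$. If $y_{l,q}$ is the measurement at $\theta_l+q/N$, set
\[
\tilde P(\zeta_l):=\sum_q\gamma_q\,\chi\bigl(d(\theta_l+q/N)\bigr)\,y_{l,q}.
\]
For $t=\infty$ the sum has the single term $q=0$, with $\gamma_0=1$. Define $\tilde Q(\zeta_l)$ in the same way with $n$ in place of $d$, so that it can be computed before $d$ is known. Let $\nu_t$ be the larger of the root mean squares of $\tilde P-P$ and $\tilde Q-Q$ over the nodes of scale $t$. By \eqref{eq:circle},
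\begin{equation}\label{eq:nuinf}
\nu_\infty\leq\sqrt2\,\|\vw\|_2/\sqrt m .
\end{equation}
For functions on the nodes of scale $t$, put
\[
[F,G]_t:=\frac1{M_t}\sum_{l:\ \abs{\theta_l}\geq p}F(\zeta_l)\overline{G(\zeta_l)},\qquad [F]_t:=[F,F]_t^{1/2}.
\]
We omit the arc $\abs\theta<p$ because $L$ and $R$ are large there when the amplitudes have a nonzero mean.

\subsection{The algorithm}
The algorithm maintains polynomials $(A,B)$ that approximate $(cL,R/c)$ for some $c\neq0$.

\smallskip\noindent\textbf{Start.} Using the nodes of scale $s_0$, compute
\[
\tilde Q_j:=\frac1{M_{s_0}}\sum_l\tilde Q(\zeta_l)\zeta_l^{-j},\qquad 0\leq j\leq s_0 .
\]
Let $j_0$ be the least $j$ with $\abs{\tilde Q_j}>1/2$. Take $d=n-j_0$, put $\tilde P_j:=\tilde Q_{j+j_0}$, and define
\[
E:=\{0\leq j\leq2Dt_0:\abs{\tilde P_j}>1/2\},\qquad E(r):=\{j\in E:\ j\leq Dt_0,\ j+r\in E\}.
\]
Let $r_1$ be the least positive element of $E$, and let $r_2$ be the least positive element of $E(r_1)$. Set
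\[
A:=\tilde P_0^{-1}\sum_{j\in E(r_1)}\tilde P_jz^j,\qquad B:=\sum_{j\in E(r_2)}\tilde P_jz^j .
\]

\smallskip\noindent\textbf{Continuation.} For $i=1,\ldots,I$, let $t=t_i$ and $s=s_i$, and do the following.
\begin{enumerate}[(a)]
\item Let $G$ be the part of $B$ of degree less than $s/D$. Declare that $j\in[0,\min\{s,d/2\}]$ belongs to $\supp L$ if
\begin{equation}\label{eq:test}
\abs{[\tilde P,z^jG]_s}>\frac{\abs{A_0}}{2\kappa}\,\|z^jG\|_s^2 .
\end{equation}
Do the same for $\supp R$, with $A$ and $B$ exchanged. Since $\supp R=d-\supp L$, these decisions determine $T_t$ and $T_t'$.
\item Replace $(A,B)$ by $(A+u,B+v)$, where $(u,v)$ solves the linear least squares problem
\begin{equation}\label{eq:LS}
\begin{gathered}
\min_{u,v}\ [\tilde P-AB-uB-Av]_t\\
\text{s.t.}\quad \supp u\subset T_t,\quad \supp v\subset T_t',\quad \ip{u,A}_t=0 .
\end{gathered}
\end{equation}
\end{enumerate}

\smallskip\noindent\textbf{Finish.} Repeat (b) with $t=\infty$ for $\lceil\log_2(1/\epsilon)\rceil$ rounds. Return the coefficient vector $\vx^\#$ of $(\|B\|_2/\|A\|_2)^{1/2}A$.

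\smallskip
The analysis uses randomness only through the next theorem.

\begin{theorem}\label{thm:random}
Under the assumptions of Theorem \ref{thm:main}, the following statements, together with those obtained by exchanging $L$ and $R$, hold with probability at least $1-2\sqrt p$.
\begin{enumerate}[\rm(i)]
\item For every scale $t$,
\[
K_t\lap\|L\|_t^2\lap K_t,\qquad \#T_t\lap K_t,\qquad \nu_t\lap\sqrt{K_t}/\Gamma .
\]
Moreover, $\abs{L(\zeta_l)}\lap\sqrt{K_t}$ whenever $\abs{\theta_l}\geq p$, and $[u]_t\leq2\|u\|_t$ for all $u$ supported on $T_t$.
\item We have $n-d\leq t_0$, the set $\supp L$ meets $[1,t_0]$, and $\abs{\tilde Q_j-Q_j}\lap\eta^6$ for $0\leq j\leq s_0$. If $j_1,j_2,\ldots$ lists the elements of $\supp L\cap[1,2Dt_0]$ followed by those of $\supp R\cap[1,2Dt_0]$, then $\sum_ln_lj_l\neq0$ for all integers $n_l$ with $0<\sum_l\abs{n_l}\leq5$.
\item For every scale $t$ and all $u,v$ supported on $T_t,T_t'$ respectively,
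\[
\begin{split}
[uR+Lv]_t^2\geq{}&\|u\|_t^2\|R\|_t^2+\|L\|_t^2\|v\|_t^2+2\re\bigl(\ip{u,L}_t\ip{R,v}_t\bigr)\\
&-\Lambda^{C_0}\eta K_t\bigl(\|u\|_t^2+\|v\|_t^2\bigr).
\end{split}
\]
\item Let $s$ be a finite scale, and let $R^\flat$ be the part of $R$ of degree less than $s/D$. Then $K_s\lap\|R^\flat\|_s^2$, and
\[
\bigl|[P,z^jR^\flat]_s-L_j\|z^jR^\flat\|_s^2\bigr|\lap\eta K_s\qquad\text{for }0\leq j\leq\min\{s,d/2\}.
\]
\end{enumerate}
\end{theorem}

The first three terms on the right in (iii) are the squared norm of $u\otimes R+L\otimes v$. Thus (iii) is a lower isometry bound on a space of sparse matrices of rank two. It plays the role that the restricted isometry property plays in \cite{XX}.

\section{Proof of Theorem \ref{thm:random}}

We begin with the matrix Bernstein inequality, which contains the scalar one.

\begin{lemma}\cite{Tropp}\label{lem:bernstein}
Let $Z_l$ be finitely many independent centered Hermitian $r\times r$ random matrices with $\|Z_l\|\leq b$ and $\|\sum_l\E Z_l^2\|\leq v$. Then, for every $\lambda>0$,
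\[
\mathbb P\Bigl(\Bigl\|\sum_lZ_l\Bigr\|\geq\lambda\Bigr)\leq2r\exp\Bigl(-\frac{\lambda^2/2}{v+b\lambda/3}\Bigr).
\]
\end{lemma}

We say that an estimate holds \emph{with overwhelming probability} if, for every fixed $\alpha$, it holds with probability at least $1-n^{-\alpha}$, with constants depending on $\alpha$. Polynomially many such estimates may be assumed simultaneously. For example, let $Z_l$ be independent positive semidefinite matrices of size at most $2n$, with $\|Z_l\|\leq b$ and $\|\sum_l\E Z_l\|\leq a$. Then, with overwhelming probability,
\begin{equation}\label{eq:psd}
\Bigl\|\sum_l(Z_l-\E Z_l)\Bigr\|\lap\sqrt{ab}+b .
\end{equation}

We shall also average over auxiliary random colourings. Suppose that $0\leq Z\leq n^{10}$ always, that $b\geq1$, and that $Z\lap b$ with overwhelming probability for each fixed colouring. Then the average of $Z$ over the colourings is $\lap b$ with overwhelming probability. This follows from Markov's inequality, applied to the fraction of colourings for which the bound fails.

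\begin{lemma}\label{lem:restrict}
Let $\Phi$ be a fixed matrix with at most $n$ rows and columns. Select its rows and columns independently, each with probability $p$, except that at most two rows and two columns are always selected. With overwhelming probability, the selected submatrix has norm $\lap\sqrt p\,\|\Phi\|+\max_{i,j}\abs{\Phi_{ij}}$.
\end{lemma}

\begin{proof}
Put $b:=p\|\Phi\|^2+\max_{i,j}\abs{\Phi_{ij}}^2$, and let $\varphi_i$ be row $i$ restricted to the selected columns. The scalar case of \eqref{eq:psd} gives $\|\varphi_i\|_2^2\lap b$ for every $i$. Condition on the columns. The sum of $\varphi_i^*\varphi_i$ over the selected rows has an expectation of norm at most $p\|\Phi\|^2+2\max_i\|\varphi_i\|_2^2\lap b$. By \eqref{eq:psd}, the sum itself has norm $\lap b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
The conjugate reflection of $\vx$ about $(n-1)/2$ is again a $(k,\kappa)$-random signal, so the exchanged statements need no separate proof. With one exception in Step 2, every estimate below holds with overwhelming probability.

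\smallskip
\textbf{Step 1}: Basic estimates. Since $pt_0=\eta^{-2}$, the signal has a nonzero entry within distance $t_0/3$ of each end. Hence $n-d\leq t_0$ and $d\geq n/2$. Condition on $j_\pm$ and $x_{j_\pm}$, and translate so that $j_-=0$. The entries $x_1,\ldots,x_{d-1}$ remain independent with their original laws. Their common mean $\mu$ satisfies $\abs\mu\leq\kappa p$.

Let $S:=\supp\vx$ and $\delta_j:=\one_{\{j\in S\}}$. Put $x_j^\circ:=x_j-\mu$ for $0<j<d$, and $x_j^\circ:=x_j$ for $j=0,d$. Then $\abs{x_j^\circ}\leq\kappa(\delta_j+p)$. For fixed coefficients $c_j$, Bernstein's inequality gives
\begin{equation}\label{eq:linear}
\Bigl|\sum_jc_jx_j^\circ\Bigr|\lap\sqrt p\,\|c\|_2+\max_j\abs{c_j},\qquad
\sum_j\abs{c_j}\delta_j\lap p\|c\|_1+\max_j\abs{c_j}.
\end{equation}

Fix a scale $t$, and write $K=K_t$, $M=M_t$ and $\rho=e^{-1/t}$. For $0\leq j\leq d$, define
\[
f_j:=\rho^jx_j,\qquad g_j:=\rho^{d-j}\bar x_j,\qquad h_j:=g_j\one_{\{j>d-\min\{t,n\}/D\}} .
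\]
Define $f^\circ,g^\circ,h^\circ$ in the same way from $x^\circ$. At $\zeta=\rho\chi(\theta)$ we have
\[
L(\zeta)=\hat f(\theta),\qquad R(\zeta)=\chi(d\theta)\hat g(-\theta).
\]
Let $a$ be any of $f,g,h$, and let $J$ be a fixed set of positions. Since $p\sum_{j\leq d}\rho^j\leq2K$, \eqref{eq:linear} and the bound on $\mu$ give
\begin{equation}\label{eq:sizes}
\begin{gathered}
\|a\|_1+\|a\|_2^2+\|a^\circ\|_2^2\lap K,\qquad \|a-a^\circ\|_2\lap\sqrt{pK},\\
\max_{\theta\in\Omega}\abs{\widehat{a^\circ\one_J}(\theta)}\lap\sqrt K .
\end{gathered}
\end{equation}
Write $\E_\theta$ for the average over $\Omega$, and let $\Omega':=\{\theta\in\Omega:\abs\theta\geq p\}$. Summation by parts gives $\abs{\hat a(\theta)-\widehat{a^\circ}(\theta)}\leq\kappa p/\abs\theta$. Therefore
\begin{equation}\label{eq:mean}
\max_{\Omega'}\abs{\hat a-\widehat{a^\circ}}\lap1,\qquad \E_\theta\one_{\Omega'}\abs{\hat a-\widehat{a^\circ}}^2\lap p .
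\end{equation}
The kernel of the omitted arc is $\psi(r):=\E_\theta\one_{\{\abs\theta<p\}}\chi(r\theta)$. It is even, and $\abs{\psi(r)}\leq\min\{3p,1/\abs r\}$ for $\abs r\leq2n$. By \eqref{eq:linear},
\begin{equation}\label{eq:kernel}
\sum_{j=0}^d(\delta_j+p)\abs{\psi(r-j)}\lap p\qquad\text{for }0\leq r\leq2n .
\end{equation}
Finally, $\abs{f_j^\circ g_j^\circ}=\rho^d\abs{x_j^\circ}^2$. We also have $\rho^dk\leq2K$, because $e^{-d/t}\leq\min\{1,t/d\}$. Hence
\begin{equation}\label{eq:overlap}
\sum_j\abs{f_j^\circ g_j^\circ}\lap K,\qquad \sum_j\abs{f_j^\circ g_j^\circ}^2\lap K^2/k .
\end{equation}

\smallskip
\textbf{Step 2}: Proof of (i) and (ii). By Chernoff's bound, the first $\min\{t,n\}/D$ positions contain at least $K/(2D)$ points of $S$, and so do the last. This gives the lower bounds on $\|L\|_t$ in (i) and on $\|R^\flat\|_s$ in (iv). The upper bounds on $\|L\|_t$, $\#T_t$ and $\abs{L(\zeta_l)}$ follow from \eqref{eq:linear}--\eqref{eq:mean}.

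The vectors $(\chi(j\theta_l))_{j\in T_t}$ have squared norm $\#T_t\lap K$ and identity second moment matrix. By \eqref{eq:psd}, their empirical second moment matrix differs from the identity by $\lap\Gamma^{-1/2}$. This gives $[u]_t\leq2\|u\|_t$.

We next bound $\nu_t$. The coefficients of $P$ have $\ell_1$ norm at most $n^3$, so the error due to Lemma \ref{lem:window} is at most $n^{-16}$. At every scale, $\sum_q\abs{\gamma_q}^2\lap K/k$. The noise $\vw'$ therefore contributes $\lap\sigma\sqrt{K/k}\leq\sqrt K/\Gamma$ at each node. By Cauchy--Schwarz, the contribution of $\vw''$ has mean square
\[
\lap\frac{K}{kM}\|\vw''\|_2^2\leq\frac{m}{k\Gamma^3}\lap\Gamma^{-2}.
\]
This proves (i).

At scale $s_0$, the variables $Q(\zeta_l)\zeta_l^{-j}$ with $0\leq j\leq s_0$ have mean $Q_j$ given $\vx$. Their modulus is at most $e\|f\|_1\|g\|_1\lap\eta^{-4}$. Since $M\geq\eta^{-20}$, Bernstein's inequality and the bound on $\nu_{s_0}$ give $\abs{\tilde Q_j-Q_j}\lap\eta^6$. The set $\supp L$ meets $[1,t_0]$ because $pt_0=\eta^{-2}$.

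A forbidden relation in (ii) involves $r\leq5$ distinct interior positions of the signal. There are $O(1)$ choices for its coefficients and for the end to which each position belongs. Given these, $r-1$ of the positions determine the last. The probability that some relation holds is thus
\[
O\bigl(p\,(2Dpt_0)^4\bigr)\lap p\,\eta^{-8}\leq\eta^2\sqrt p,
\]
so it is at most $\sqrt p$. This is the exception mentioned above, and (ii) follows.

\smallskip
\textbf{Step 3}: Proof of (iii). Absorb the weights into $u$ and $v$, and index both by positions in $S$, as we did for $L$ and $R$. We may assume $\|u\|_2^2+\|v\|_2^2=1$. Then
\[
(uR+Lv)(\zeta)=\chi(d\theta)H(\theta),\qquad H(\theta):=\hat u(\theta)\hat g(-\theta)+\hat f(\theta)\hat v(-\theta),
\]
and the main term in (iii) is $\|ug^T+fv^T\|_F^2$. All the estimates in this step are uniform in $(u,v)$.

Given $\vx$, the quadratic form $[uR+Lv]_t^2$ is a sum of $M$ independent positive semidefinite forms. By \eqref{eq:sizes} and \eqref{eq:mean}, each has norm $\lap K(\#T_t+\#T_t')/M\lap K/\Gamma$, and the expectation of the sum has norm $\lap K$. So \eqref{eq:psd} gives
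\begin{equation}\label{eq:sample}
\bigl|[uR+Lv]_t^2-\E_\theta\one_{\Omega'}\abs H^2\bigr|\lap K\Gamma^{-1/2}.
\end{equation}
Define $H^\circ$ by replacing $f,g$ with $f^\circ,g^\circ$. By \eqref{eq:sizes} and \eqref{eq:mean}, this changes $\E_\theta\one_{\Omega'}\abs H^2$ by $\lap\sqrt K$. By \eqref{eq:kernel} and Schur's test, $(\psi(i-j))_{i,j\in S}$ has norm $\lap p$. Hence the omitted arc contributes $\lap pK$ to $\E_\theta\abs{H^\circ}^2$, and
\begin{equation}\label{eq:center}
\bigl|\E_\theta\one_{\Omega'}\abs H^2-\E_\theta\abs{H^\circ}^2\bigr|\lap\eta K .
\end{equation}
The same replacement changes the main term by $\lap\sqrt p\,K$.

For the rest of this step, $f$ and $g$ stand for $f^\circ$ and $g^\circ$. Put $Y:=ug^T+fv^T$. Discarding the constant coefficient of $H^\circ$, we obtain
\begin{equation}\label{eq:quad}
\E_\theta\abs{H^\circ}^2\geq\sum_{i-j=i'-j'\neq0}Y_{ij}\bar Y_{i'j'}
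=\|Y\|_F^2-\sum_j\abs{Y_{jj}}^2+2\re\Sigma_3+\Sigma_4 .
\end{equation}
Here $\Sigma_3$ collects the terms with $i'=j$, its conjugate collects those with $j'=i$, and $\Sigma_4$ collects those with four distinct indices. The entries of $f$ and $g$ are at most $2\kappa$ in modulus, so $\sum_j\abs{Y_{jj}}^2\lap1$.

We first bound $\Sigma_3=\sum_j\sum_{r\neq0}Y_{j+r,j}\bar Y_{j,j-r}$. Restoring the terms with $r=0$ and expanding, we find
\[
\begin{split}
\Sigma_3+\sum_j\abs{Y_{jj}}^2=\sum_j\Bigl(&g_j\bar u_j(u*\bar g)_{2j}+v_j\bar f_j(f*\bar v)_{2j}\\
&+v_j\bar u_j(f*\bar g)_{2j}+g_j\bar f_j(u*\bar v)_{2j}\Bigr).
\end{split}
\]
By \eqref{eq:sizes}, $\|u*\bar g\|_2+\|f*\bar v\|_2\lap\sqrt K$. Thus the first two sums are $\lap\sqrt K$.

For the third sum, group the terms of $(f*\bar g)_r$ according to the pairs $\{i,r-i\}$. The groups are independent and $\lap1$ in modulus. All but three of them are centered, and their total variance is $\lap K$. Hence $\abs{(f*\bar g)_r}\lap\sqrt K$ for every $r$, and the third sum is $\lap\sqrt K$.

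The same grouping gives $\#(S\cap(r-S))\lap pk+1$ for every $r$. By Cauchy--Schwarz, $\|u*\bar v\|_2^2\lap pk+1$. Together with \eqref{eq:overlap}, this shows that the fourth sum is $\lap K\sqrt{p+1/k}$. We conclude that
\begin{equation}\label{eq:S3}
\abs{\Sigma_3}\lap\eta K .
\end{equation}

To bound $\Sigma_4$, colour the positions independently and uniformly with four colours. Then $\Sigma_4$ is $4^4$ times the average of the sum in which $i,j,i',j'$ have colours $1,2,3,4$, respectively. Fix a colouring and expand
\[
Y_{ij}\bar Y_{i'j'}=(u_ig_j+f_iv_j)\overline{(u_{i'}g_{j'}+f_{i'}v_{j'})}.
\]
In each of the four resulting sums, two indices carry $u$ or $v$, and the other two carry $f$ or $g$. Summing over the latter two leaves a sesquilinear form whose matrix $\Phi$ is Toeplitz or Hankel. For example, the terms $u_ig_j\bar u_{i'}\bar g_{j'}$ and $u_ig_j\bar f_{i'}\bar v_{j'}$ give
\[
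\Phi_{ii'}=\sum_{j-j'=i-i'}g_j\bar g_{j'}\qquad\text{and}\qquad\Phi_{ij'}=\sum_{j+i'=i+j'}g_j\bar f_{i'},
\]
with each index restricted to its colour. The other two terms are symmetric to these.

Up to the order of its columns, $\Phi$ is a submatrix of an $N\times N$ circulant. Each eigenvalue of this circulant is a product of two factors of the kind bounded in the last part of \eqref{eq:sizes}. So $\|\Phi\|\lap K$. Conditioning on one of the two summation colours and applying \eqref{eq:linear} to the other shows that every entry of $\Phi$ is $\lap\sqrt K$.

The form involves only the rows and columns of $\Phi$ that lie in $S$. These selections are independent of each other and of $\Phi$, because they have different colours. Lemma \ref{lem:restrict} therefore bounds the form by $\lap\sqrt p\,K+\sqrt K$. Averaging over the colourings gives
\begin{equation}\label{eq:S4}
\abs{\Sigma_4}\lap\eta K .
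\end{equation}
Statement (iii) follows from \eqref{eq:sample}--\eqref{eq:S4}.

\smallskip
\textbf{Step 4}: Proof of (iv). Take $t=s$ in Step 1, so that $R^\flat(\zeta)=\chi(d\theta)\hat h(-\theta)$. Then $\rho^{-j}[P,z^jR^\flat]_s$ is the empirical mean of
\[
\one_{\Omega'}(\theta)\,\hat f(\theta)\,\hat g(-\theta)\,\overline{\hat h(-\theta)}\,\chi(-j\theta),
\]
and we must compare it with $f_j\|h\|_2^2$. The displayed function is $\lap K^{3/2}$ in modulus. Its empirical mean thus differs from its average over $\Omega$ by $\lap K^{3/2}/\sqrt M\leq K\Gamma^{-1/2}$. By \eqref{eq:sizes} and \eqref{eq:mean}, replacing $f,g,h$ by $f^\circ,g^\circ,h^\circ$ changes both this average and $f_j\|h\|_2^2$ by $\lap\sqrt p\,K$. We again drop the superscripts. The average is then
\[
\sum_{a,b,c}f_ag_b\bar h_c\,\phi(a-b+c-j),\qquad \phi(r):=\one_{\{r=0\}}-\psi(r).
\]

The terms with $b=c$ sum to $\|h\|_2^2\bigl(f_j-\sum_af_a\psi(a-j)\bigr)$. By \eqref{eq:kernel}, this differs from $f_j\|h\|_2^2$ by $\lap pK$.

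Next consider the terms with $b\neq c$ and $a\in\{b,c\}$. The argument of $\phi$ is $c-j$ or $2c-b-j$. Both are positive, since $h_c\neq0$ forces $c>3d/4$, while $b\leq d$ and $j\leq d/2$. Only $\psi$ contributes, and \eqref{eq:kernel} and \eqref{eq:overlap} bound the total by $\lap pK$.

For the terms with $a,b,c$ distinct, use a random colouring with three colours. For a fixed colouring, the sum equals $\sum_af_a\beta_a$ over the first colour, where
\[
\beta_a=\E_\theta\one_{\Omega'}(\theta)\,\hat g(-\theta)\,\overline{\hat h(-\theta)}\,\chi((a-j)\theta)
\]
and $g,h$ are restricted to the second and third colours. Parseval's identity and \eqref{eq:sizes} give $\|\beta\|_2\lap K$. Given $h$, each $\beta_a$ is a linear form in $g$ whose coefficients have $\ell_2$ norm at most $\|h\|_2$. So $\abs{\beta_a}\lap\sqrt K$ by \eqref{eq:linear}. Since $\beta$ is independent of the entries of the first colour, \eqref{eq:linear} now gives
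\[
\Bigl|\sum_af_a\beta_a\Bigr|\lap\sqrt p\,K+\sqrt K\lap\eta K .
\]
Averaging over the colourings proves (iv). The total failure probability is at most $\sqrt p+1/n\leq2\sqrt p$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Throughout this section we assume the conclusions (i)--(iv) of Theorem \ref{thm:random}. We measure the error at scale $t$ by
\[
\Err_t(A,B):=\min_{c\neq0}\bigl(\|A/c-L\|_t+\|cB-R\|_t\bigr).
\]
Replacing $(A,B)$ by $(cA,B/c)$ leaves the test \eqref{eq:test} unchanged, commutes with step (b), and changes $\vx^\#$ only by a phase. In analysing any one step, we may therefore assume that the minimum is attained at $c=1$.

The following lemma shows that step (b) squares the error, up to noise.

\begin{lemma}\label{lem:newton}
Let $t$ be a scale, let $A,B$ be supported on $T_t,T_t'$, and assume that $\Err:=\Err_t(A,B)\leq3\eta$. Then \eqref{eq:LS} has a unique solution $(u,v)$, and
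\begin{equation}\label{eq:newton}
\Err_t(A+u,B+v)\leq\frac{2\nu_t}{\min\{\|L\|_t,\|R\|_t\}}+\Lambda^{C_0}\bigl(\Err^2+n^{-10}\one_{\{t<\infty\}}\bigr).
\end{equation}
With the norm $(\|u\|_t^2\|B\|_t^2+\|A\|_t^2\|v\|_t^2)^{1/2}$ on the unknowns, problem \eqref{eq:LS} has condition number $\lap1$.
\end{lemma}

\begin{proof}
We omit the subscript $t$ and assume $\|A-L\|+\|B-R\|=\Err$. Put $c:=\|A\|^2/\ip{L,A}$, $L':=cL$ and $R':=R/c$. Then $\abs{1/c-1}\leq\Err/\|A\|\lap\Err/\sqrt K$, so
\begin{equation}\label{eq:gauge}
\ip{L'-A,A}=0,\qquad \|L'-A\|+\|R'-B\|\lap\Err .
\end{equation}
Let $u^*$ and $v^*$ be the parts of $L'-A$ and $R'-B$ of degree at most $Dt$. By \eqref{eq:gauge}, the pair $(u^*,v^*)$ is feasible for \eqref{eq:LS}. The remaining parts, which we call the tails, vanish if $t=\infty$. Otherwise their weights are below $e^{-D}=n^{-20}$, so their norms and their values at the nodes are at most $n^{-18}$.

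For any $u,v$ supported on $T,T'$, Cauchy--Schwarz and (i) give
\begin{equation}\label{eq:product}
[uv]\leq\sqrt{\#T}\,\|u\|\,[v]\lap\sqrt K\,\|u\|\|v\| .
\end{equation}
Let $(u,v)$ be feasible, and put $\mathcal M(u,v):=(\|u\|^2\|R'\|^2+\|L'\|^2\|v\|^2)^{1/2}$. By (i), $\sqrt K(\|u\|+\|v\|)\lap\mathcal M(u,v)$. Also
\[
\abs{\ip{u,L'}}=\abs{\ip{u,L'-A}}\lap\eta\|u\|.
\]
Applying (iii) to $(u/c,cv)$, we obtain $[uR'+L'v]\geq0.9\,\mathcal M(u,v)$. By \eqref{eq:gauge}, \eqref{eq:product} and the bound on the tails, replacing $(L',R')$ by $(A,B)$ changes the left side by $\lap\eta\,\mathcal M(u,v)$. Together with the upper bounds in (i), this gives
\begin{equation}\label{eq:conditioning}
\mathcal M(u,v)/\sqrt2\leq[uB+Av]\lap\mathcal M(u,v).
\end{equation}
Uniqueness and the bound on the condition number follow.

The residual at $(u^*,v^*)$ is
\[
\tilde P-AB-u^*B-Av^*=(\tilde P-P)+\bigl(L'R'-(A+u^*)(B+v^*)\bigr)+u^*v^* .
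\]
Let $\varrho$ be its seminorm. The middle term involves the tails, so \eqref{eq:gauge} and \eqref{eq:product} give
\[
\varrho\leq\nu+\Lambda^{C_0}\sqrt K\,\bigl(\Err^2+n^{-10}\one_{\{t<\infty\}}\bigr).
\]
If $(u,v)$ solves \eqref{eq:LS}, then $(u-u^*)B+A(v-v^*)$ is an orthogonal projection of this residual. By \eqref{eq:conditioning},
\[
\|R\|\,\|(u-u^*)/c\|+\|L\|\,\|c(v-v^*)\|\leq\sqrt2\,\mathcal M(u-u^*,v-v^*)\leq2\varrho .
\]
Up to the tails, $(u-u^*)/c$ and $c(v-v^*)$ are $(A+u)/c-L$ and $c(B+v)-R$. This proves \eqref{eq:newton}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We saw in Section \ref{sec:alg} that $m\lap\Gamma k$, so $m\leq k\Gamma^2$. Count the start as round $0$. We claim that, after possibly exchanging $L$ and $R$, the pair obtained in round $i$ satisfies
\begin{equation}\label{eq:invariant}
\supp A\subset T_{t_i},\qquad\supp B\subset T'_{t_i},\qquad\Err_{t_i}(A,B)\leq\eta .
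\end{equation}

\smallskip
\textbf{Step 1}: The start. The lowest nonzero coefficient of $Q$ is $Q_{n-d}=L_0R_0$, of modulus at least $1$. By (ii), the algorithm finds $d$ correctly, and $\abs{\tilde P_j-P_j}\lap\eta^6$ for $0\leq j\leq2Dt_0$.

Let $U:=\supp L\cap[0,2Dt_0]$ and $V:=\supp R\cap[0,2Dt_0]$. Both sets contain $0$. By (ii), the sums $a+b$ with $(a,b)\in U\times V$ are distinct. Hence $P_{a+b}=L_aR_b$ whenever $a+b\leq2Dt_0$, and
\[
E=(U+V)\cap[0,2Dt_0].
\]
We show that $E(r)=T_{t_0}$ for every $r\in V\cap[1,t_0]$. The inclusion $T_{t_0}\subset E(r)$ is immediate. Conversely, suppose that $a+b\in E(r)$ with $b>0$. Then $a+b+r=a'+b'$ for some $(a',b')\in U\times V$. The coefficients of the positive elements of $V$ in this relation have sum at least $1$, so the relation is one of those excluded by (ii). Symmetrically, $E(r)=T'_{t_0}$ for every $r\in U\cap[1,t_0]$.

The number $r_1$ lies in $U\cup V$ and is at most $t_0$. Exchange $L$ and $R$ if necessary, so that $r_1\in V$. Then $E(r_1)=T_{t_0}$, so $r_2\in U\cap[1,t_0]$ and $E(r_2)=T'_{t_0}$. On these sets, the coefficients of $L_0A$ and $B/L_0$ differ from those of $L$ and $R$ by $\lap\eta^6$. There are $\lap\eta^{-2}$ such coefficients, and all the other nonzero coefficients of $L$ and $R$ have weight below $n^{-20}$. Thus $\Err_{t_0}(A,B)\lap\eta^5$, which proves \eqref{eq:invariant} for $i=0$.

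\smallskip
\textbf{Step 2}: The continuation. Assume \eqref{eq:invariant} for $i-1$, and write $t'=t_{i-1}$, $t=t_i$ and $s=s_i$. Since $t'\leq t\leq(1+1/D)t'$, we have $e^{-j/t}\leq e\cdot e^{-j/t'}$ for $j\leq Dt'$. For $j>Dt'$, we have $A_j=B_j=0$ and $e^{-j/t}\leq n^{-10}$. Hence
\[
\Err_t(A,B)\leq3\eta .
\]
Normalize so that $\|A-L\|_t+\|B-R\|_t\leq3\eta$.

We next show that step (a) makes no mistakes. Since $s/D\leq t$, we have $\|G-R^\flat\|_s\leq9\eta$. Both polynomials are supported on $T_s'$. By (i), $[P]_s\lap K_s$ and $[G]_s\lap\sqrt{K_s}$, so
\[
\bigl|[\tilde P,z^jG]_s-[P,z^jR^\flat]_s\bigr|\leq\nu_s[G]_s+[P]_s[G-R^\flat]_s\lap\eta K_s .
\]
For $j\leq s$, statement (iv) gives $K_s\lap\|z^jR^\flat\|_s^2$, and $\|z^jG\|_s^2$ differs from $\|z^jR^\flat\|_s^2$ by $\lap\eta K_s$. Using (iv) again, we obtain
\[
\left|\frac{[\tilde P,z^jG]_s}{\|z^jG\|_s^2}-L_j\right|\lap\eta\qquad\text{for }0\leq j\leq\min\{s,d/2\}.
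\]
In particular, this error is less than $1/(3\kappa)$. The threshold $\abs{A_0}/(2\kappa)$ lies in $[1/(3\kappa),2/3]$, and every nonzero $L_j$ has modulus at least $1$. So the test \eqref{eq:test} is correct. The same argument applies to $R$.

Step (b) therefore uses the true sets $T_t$ and $T_t'$. By Lemma \ref{lem:newton} and (i), the new error is $\lap\Gamma^{-1}+\eta^2+n^{-10}$, which makes it at most $\eta$. This proves \eqref{eq:invariant}.

\smallskip
\textbf{Step 3}: The finish. After round $I$ the whole support is known. Passing from scale $n$ to scale $\infty$ increases the weights by at most the factor $e$, so $\Err_\infty(A,B)\leq3\eta$. We have $\|L\|_2=\|R\|_2=\|\vx\|_2$. By Lemma \ref{lem:newton}, each round replaces an error $\Err\leq3\eta$ by an error of at most
\begin{equation}\label{eq:recurrence}
2.1\,\nu_\infty/\|\vx\|_2+\Err/2 .
\end{equation}
By (i), this is again at most $3\eta$. After $\lceil\log_2(1/\epsilon)\rceil$ rounds,
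\[
\Err\leq4.2\,\nu_\infty/\|\vx\|_2+\epsilon/2 .
\]
Normalize so that $\|A-L\|_2+\|B-R\|_2=\Err$. The output is a positive multiple of $A$ whose norm lies between $\|A\|_2$ and $\|B\|_2$. These two norms differ by at most $\Err$, so $\|\vx^\#-L\|_2\leq2\Err$. Together with \eqref{eq:nuinf}, this gives \eqref{eq:error}. Since $\supp A\subset\supp L$ and $\|A-L\|_2<1$, the two supports coincide.

\smallskip
\textbf{Step 4}: The cost. We count the evaluation of an elementary function as one operation. Forming all the values $\tilde P(\zeta_l)$ and $\tilde Q(\zeta_l)$ takes $O(m)$ operations, and $m\lap\Gamma k\leq n$. The arguments of the nodes lie in $\Omega$. Hence the start, each step (a), and each multiplication by the matrix of \eqref{eq:LS} or its adjoint take $O(1)$ FFTs of length $N$ and $O(m+n)$ further operations.

Problem \eqref{eq:LS} has condition number $\lap1$. The conjugate gradient method therefore solves it to relative accuracy $n^{-10}$ in $\lap1$ iterations. By the proof of Lemma \ref{lem:newton}, the exact solution has norm $\lap\Err+\nu_t/\sqrt{K_t}+n^{-10}\one_{\{t<\infty\}}$. The inexact solution adds at most $n^{-9}$ times this expression to \eqref{eq:newton}, so \eqref{eq:invariant} and \eqref{eq:recurrence} remain valid. There are $I+\lceil\log_2(1/\epsilon)\rceil$ rounds. The total cost is thus $\lap n\log(2/\epsilon)$, and hence at most $n\Gamma\log(2/\epsilon)$.
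\end{proof}

\end{document}
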